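\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{DEF}[thm]{Definition}
\newtheorem{hyp}{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\R{{\mathbb R}}
\def\e{\varepsilon}
\def\S{{\mathcal S}}
\def\V{{\mathcal V}}
\def\A{{\mathbf A}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}

\begin{document}

\title{Regularity of Moving Contact Lines and the Formation of Wedges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the contact line of a quasi-static capillary drop whose normal velocity is a power law in the contact angle. For every strongly star-shaped viscosity solution, in any dimension and with no smallness assumption, we prove that the contact angle is continuous for positive times and that the contact line is real analytic exactly where the angle is not zero. The remaining set has zero surface measure at every positive time, and all blow-ups there are convex. Singular points do occur: an analytic, uniformly convex drop can develop a wedge. We also prove that star-shaped solutions are unique, and that the global solutions of Feldman and Kim become analytic and convex in finite time. The main step is a Liouville theorem for Lipschitz fronts which allows the contact angle to degenerate.
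\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $N\ge 2$ and $V>0$. This paper concerns the height $u(x,t)\ge0$ of a drop which evolves according to
\begin{equation}\label{PV}\tag{P-V}
\left\{\begin{array}{lll}
-\Delta u=\lambda(t)&\text{in}&\Omega_t=\{u(\cdot,t)>0\}\subset\R^N,\\[1mm]
\V=F(|Du|)&\text{on}&\Gamma_t=\partial\Omega_t,
\end{array}\right.
\qquad \int u(\cdot,t)\,dx=V .
\end{equation}
Here $\V$ is the outward normal velocity of the \emph{contact line} $\Gamma_t$, the slope $|Du|$ represents the \emph{contact angle}, and $\lambda(t)$ is fixed by the volume. Our global results are for the laws
\begin{equation}\label{power}
F(s)=s^p-1,\qquad p>0 .
\end{equation}
Our local results hold for general increasing analytic $F$.

Write $\S_{r,R}$ for the class of open sets $B_r\subset D\subset B_R$ which are star-shaped with respect to every point of $B_r$. For $p=2$, Feldman and Kim \cite{FK} constructed global viscosity solutions from initial sets with \emph{$\rho$-reflection} (see Section \ref{sec:main}). These solutions stay in a class $\S_{r,R}$ and approach a round drop modulo translations. The regularity obtained there for the contact line is Lipschitz in space and H\"older in time. Whether it becomes smooth, even for large times, was left open, and so was the uniqueness of the solution. On the other hand, the computations in \cite{Gl} suggest that a receding contact line may develop a wedge.

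Our aim is to settle these questions. We show that the only way for the contact line to be singular is for the contact angle to vanish, and that this does happen. Below, $\Omega$ and $\Gamma$ are the space-time sets with slices $\Omega_t$ and $\Gamma_t$.

\begin{thm}\label{main}
Assume \eqref{power}. Let $u$ be a viscosity solution of \eqref{PV} with $\Omega_t\in\S_{r,R}$ for $0\le t\le T$ (Definition \ref{def:star}), where $0<r<R$ are arbitrary. Then the following holds.
\begin{enumerate}[(a)]
\item $|Du|\le C(1+1/t)^{1/p}$ with $C=C(N,p,V,r,R)$, and $\Gamma$ is locally Lipschitz in space and time for $t>0$. The gradient $Du$ extends continuously from $\Omega$ to $\ov\Omega\cap\{t>0\}$.
\item Let $\Sigma_t=\{x\in\Gamma_t: Du(x,t)=0\}$ for $t>0$. Near each point of $\Gamma_t\setminus\Sigma_t$ the contact line is real analytic in space and $C^1$ in space-time, and $\V=F(|Du|)$ holds classically. At no point of $\Sigma_t$ does $\Omega_t$ have an interior ball.
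\item For every $t>0$ the set $\Sigma_t$ is closed and $\mathcal H^{N-1}(\Sigma_t)=0$.
\item Every blow-up of $\Omega$ at a point of $\Sigma_t$ is a family of convex sets which recede with speed one.
\item $u$ is the only star-shaped solution with initial set $\Omega_0$ and volume $V$.
\end{enumerate}
\end{thm}

\begin{thm}\label{main2}
Let $p=2$, and let $u$ be the global solution of \cite{FK}, starting from a set with $\rho$-reflection as in Theorem \ref{FKthm}.
\begin{enumerate}[(a)]
\item There is $T_*<\infty$ such that, for $t\ge T_*$, the solution is classical and $\Omega_t$ is uniformly convex with real analytic boundary. Modulo translations, $\Gamma_t$ converges to the equilibrium sphere in every $C^k$ norm.
\item There is such an initial set, uniformly convex and with analytic boundary, with the following property. For a set of times of positive measure, $\Sigma_t$ contains an $(N-2)$-dimensional sphere along which the tangent cone of $\Omega_t$ is a wedge of half-angle $\theta(t)<\pi/2$. At these times the edge recedes with speed $1/\sin\theta(t)$.
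\end{enumerate}
\end{thm}

\begin{rem}
Nothing is assumed about the size of the Lipschitz constant, the sign of the velocity, or the nondegeneracy of $u$. Parts (b)--(d) of Theorem \ref{main} and the continuity of $Du$ come from a purely local statement, Theorem \ref{local}. By Theorem \ref{main2}(b), the degenerate points cannot be excluded.
\end{rem}

\begin{rem}
The uniqueness of the limiting ball in \cite[Proposition 5.2]{FK} and the exponential rate in \cite[Theorem 2]{Fe} were proved under the hypothesis of uniform regularity. Theorem \ref{main2}(a) verifies this hypothesis for $t\ge T_*$.
\end{rem}

\begin{rem}
We do not know whether $\Sigma_t$ always has dimension at most $N-2$. We do not address existence for $p\neq2$, nor topological changes.
\end{rem}

\subsection{The Model}
Problem \eqref{PV} describes a thin drop whose surface relaxes much faster than its contact line moves \cite{Gr}. The case $p=2$ is formally the gradient flow of $\int|Du|^2+|\Omega_t|$, and $p=3$ is the law associated with Tanner \cite{Ta}. Weak solutions were built in \cite{GlK,GrK}, and short-time classical solutions in \cite{EG}. Glasner and Kim \cite{GlK} proved uniqueness provided the front velocity is bounded above. Chau and Weinkove \cite{CW} showed that convexity can be lost.

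Since $F(0)=-1$, a smooth contact line cannot recede faster than one. Blake and Ruschak \cite{BR} explained the corners seen in experiments by such a maximal speed: the line tilts, so that its normal speed remains admissible (see also \cite{PFL}). The speed $1/\sin\theta$ in Theorem \ref{main2}(b) is their relation.

For the stationary problem, Lipschitz free boundaries are smooth by the work of Caffarelli \cite{Ca} and De Silva \cite{DS}. The closest evolution problem is the Hele-Shaw flow $\V=|Du|$. Its smoothing was proved for small Lipschitz constants by Choi, Jerison and Kim \cite{CJK}, and for flat fronts by Chang-Lara and Guillen \cite{CG}. Nearly flat fronts with a source and a drift are treated in \cite{KZ,Zh}; see also \cite{AK}. For the two-phase Stefan problem, Lipschitz fronts are regular under a nondegeneracy hypothesis \cite{ACS}. As far as we know, no regularity beyond that of \cite{FK} was available for viscosity solutions of \eqref{PV}.

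\subsection{Main challenges and strategy}
Near a graph $\{x_N>h(x',t)\}$ the problem behaves like a Hamilton--Jacobi equation with a diffusion of order one. The strength of the diffusion is $|Du|F'(|Du|)$, which is a priori neither bounded above nor bounded below.

We obtain the upper bound by comparing the solution with a dilation of itself at an earlier time. Dilating by $e^\delta$ costs a factor $1+C\delta$ in the slope. If the velocity at the touching point is very large, then most of the nearby front lags behind, and this gains a much larger factor.

No lower bound is true. What replaces it is the observation that, with $\jp\xi=(1+|\xi|^2)^{1/2}$,
\[
\Phi(\nabla h,h_t):=-h_t-F(0)\jp{\nabla h}=\jp{\nabla h}\big(F(|Du|)-F(0)\big)
\]
is a \emph{convex} function of the space-time gradient of $h$, and it vanishes exactly at the degenerate points. So its maximum is approached in the nondegenerate region. There the front is smooth and the Hopf lemma can be used. This gives a Liouville theorem, and compactness gives the rest.

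Convex functions of the gradient are used in a related way for very degenerate elliptic equations \cite{SV,CF,Mo}. Our treatment of flat fronts adapts the method of \cite{DS}, with time-dependent slopes as in \cite{CG,DFS} and a barrier in the spirit of \cite{Si,CG}.

\subsection{Outline of the paper}
Section \ref{sec:visc} fixes the notion of solution. Section \ref{sec:vel} proves the velocity bound and uniqueness. Section \ref{sec:flat} treats flat fronts. Section \ref{sec:lip} contains the Liouville theorem and the local regularity theorem. Theorems \ref{main} and \ref{main2} are proved in Section \ref{sec:main}. Two technical proofs are given in the appendices.

\section{Viscosity Solutions}\label{sec:visc}

\subsection{Basic Definitions and Assumptions}
We write $x=(x',x_N)$, $D=D_x$, $\nabla=D_{x'}$, $Q_\rho=B_\rho\times(-\rho,0]$ and $Q_\rho(X)=X+Q_\rho$. The following is assumed throughout.

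\begin{hyp}
$F$ is continuous on $[0,\infty)$ and real analytic on $(0,\infty)$, with $F'>0$ there and $F(1)=0$. We set $c_*=-F(0)>0$.
\end{hyp}

\begin{DEF}\label{def:sol}
Let $\lambda(t)\ge0$ be continuous. A \emph{solution} in a space-time cylinder is a pair $(\Omega,u)$ with the following properties. The set $\Omega$ is relatively open. Near each point of its boundary $\Gamma$, after a rotation in $x$, it has the form $\{x_N>h(x',t)\}$ with $h$ continuous and uniformly Lipschitz in $x'$. The function $u\ge0$ is continuous, vanishes outside $\Omega$, and satisfies $-\Delta u=\lambda(t)$ in $\Omega_t$. Finally, if $X\in\Gamma$, $\varphi\in C^{2,1}$, $\varphi(X)=0$, $D\varphi(X)\ne0$ and $\rho>0$, then
\begin{enumerate}[(i)]
\item $u\le\varphi$ in $\ov\Omega\cap Q_\rho(X)$ implies $\varphi_t\le F(|D\varphi|)|D\varphi|$ at $X$;
\item $u\ge\varphi$ in $Q_\rho(X)$ implies $\varphi_t\ge F(|D\varphi|)|D\varphi|$ at $X$.
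\end{enumerate}
\end{DEF}

We keep $\Omega$ as part of the data because blow-up limits may have $u\equiv0$. No condition on $\Delta\varphi$ is needed. Indeed, replacing $\varphi$ by
\[
(1\pm\eta)\varphi\mp K\varphi^2\pm|x-x_0|^2\pm\eta(t_0-t),\qquad X=(x_0,t_0),
\]
makes the contact strict and gives $\Delta\varphi$ a large value of the favorable sign. This has two standard consequences. First, the viscosity solutions of \cite{FK}, which are defined by comparison with strict classical barriers, satisfy (i) and (ii). Second, solutions are stable under locally uniform convergence of $(h,u,\lambda)$ with a uniform Lipschitz bound in $x'$.

The rescaling $u_{X,\rho}(x,t)=\rho^{-1}u(x_0+\rho x,t_0+\rho t)$, together with the rescaled set, is a solution with right-hand side $\rho\lambda$. A \emph{blow-up} is a locally uniform limit of such rescalings as $\rho\to0$. The \emph{planar solutions} are $a(x\cdot n+F(a)t+\mathrm{const})_+$, with $a>0$ and $|n|=1$.

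The next lemma lets us test with sets instead of functions. It is a variant of the expansions at one-sided regular points in \cite[Chapter 11]{CS}, and is proved in Appendix \ref{app:slope}.

\begin{lem}\label{slope}
Let $(x_0,t_0)\in\Gamma$. Let $B(t)$, for $t\le t_0$ near $t_0$, be open balls whose centers and radii are $C^1$ in $t$, with $x_0\in\partial B(t_0)$. Let $n$ be a unit normal to $\partial B(t_0)$ at $x_0$, and let $\V$ be the normal velocity of $\partial B(t)$ at $(x_0,t_0)$ in the direction $-n$.
\begin{enumerate}[(a)]
\item If $u>0$ in $\Omega$, $B(t)\subset\Omega_t$, and $n$ points into $B(t_0)$, then
$\V\ge F\big(\limsup_{\ell\downarrow0}u(x_0+\ell n,t_0)/\ell\big)$.
\item If $B(t)\cap\Omega_t=\emptyset$ and $n$ points out of $B(t_0)$, then
$\V\le F\big(\liminf_{\ell\downarrow0}u(x_0+\ell n,t_0)/\ell\big)$.
\end{enumerate}
\end{lem}

\begin{lem}\label{balls}
Let $s<t$.
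\begin{enumerate}[(a)]
\item If $u>0$ in $\Omega$ and $B_\ell(y)\subset\Omega_s$, then $B_{\ell-c_*(t-s)}(y)\subset\Omega_t$.
\item Suppose $B_\ell(y)\cap\Omega_s=\emptyset$ and $u\le A\ell$ in $B_{2\ell}(y)\times[s,t]$. Put $\ell'=\ell-(t-s)F\big(C_N(A+\ell\sup\lambda)\big)$. If $\ell/2\le\ell'\le3\ell/2$, then $B_{\ell'}(y)\cap\Omega_t=\emptyset$.
\end{enumerate}
\end{lem}

\begin{proof}
Start from a slightly smaller ball, and let its radius change at a slightly smaller rate than the stated one. At the first time it touches $\Gamma$, Lemma \ref{slope} gives a contradiction. In (b) we use that a radial barrier bounds the slope at the touching point by $C_N(A+\ell\sup\lambda)$.
\end{proof}

\subsection{Star-shaped Solutions}
Let $w_D$ be the torsion function of $D$, that is, $-\Delta w_D=1$ in $D$ and $w_D=0$ outside $D$.

\begin{DEF}\label{def:star}
A \emph{star-shaped solution} of \eqref{PV} on $[0,T]$ is a family $\Omega_t\in\S_{r,R}$, continuous in the Hausdorff distance, such that $u=\lambda(t)w_{\Omega_t}$ with $\lambda(t)=V/\int w_{\Omega_t}$ satisfies Definition \ref{def:sol} for $0<t\le T$.
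\end{DEF}

Sets $D\in\S_{r,R}$ are uniformly Lipschitz domains, and
\begin{equation}\label{dil}
D+B_{r\delta}\subset e^\delta D\qquad(\delta>0).
\end{equation}
In particular $c\le\lambda\le C$ and $u\le C$. For the laws \eqref{power}, Lemma \ref{balls}(a) and \eqref{dil} show that, with $K_0=2/r$,
\begin{equation}\label{mono}
e^{K_0t}\Omega_t\ \text{ is nondecreasing},\qquad e^{-(N+2)K_0t}\lambda(t)\ \text{ is nonincreasing}.
\end{equation}

We use the following facts about harmonic functions in Lipschitz domains \cite{JK,CS}. For $\xi\in\partial D$ and small $\ell$, let $P_\ell\in D\cap B_{\ell/2}(\xi)$ be a point at distance at least $c\ell$ from $\partial D$. The constants depend only on $N,r,R$.
\begin{enumerate}
\item[(E1)] If $y\in D$ and $d=\dist(y,\partial D)$, then $\sup_{B_{Kd}(y)}w_D\le C_Kw_D(y)$. Hence $\sup_{B_\ell(\xi)}w_D$ is doubling in $\ell$ and comparable to $w_D(P_\ell)$.
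\item[(E2)] There is $\theta\in(0,1/2)$ such that, if $H_1,H_2\ge0$ are harmonic in $D\cap B_\ell(\xi)$ and $H_1$ vanishes on $\partial D\cap B_\ell(\xi)$, then $H_2(P_\ell)H_1\le CH_1(P_\ell)H_2$ in $D\cap B_{\theta\ell}(\xi)$.
\item[(E3)] Let $\omega$ and $G$ be the harmonic measure and the Green function with pole $P_\ell$. Then $\omega(B_\ell(\xi))\ge c$, and $G\le C\ell^{2-N}$ outside $B_{c\ell/2}(P_\ell)$. Also $\omega(B_{\delta/2}(\zeta))\le C\delta^{N-2}\sup_{B_\delta(\zeta)}G$ for $\zeta\in\partial D$ and $\delta\ll\ell$.
\end{enumerate}
Here (E2) is the boundary Harnack principle. Fact (E1) follows from the Carleson and Harnack inequalities, because $w_D$ differs from its harmonic replacement at scale $Kd$ by $O(K^2d^2)$, while $w_D(y)\ge d^2/2N$.

\section{Velocity Bounds and Uniqueness}\label{sec:vel}

In this section $F(s)=s^p-1$, and constants depend only on $N,p,V,r,R$.

\subsection{Comparison at Two Different Times}
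Let $\Omega^1,\Omega^2$ be star-shaped solutions, with multipliers $\lambda_1,\lambda_2$. Put $\kappa=r/4$ and
\[
d(t,s)=\inf\{\delta>0:\ \Omega^1_t+B_{\kappa\delta}\subset e^\delta\Omega^2_s\}.
\]
By \eqref{dil}, the inclusion holds for all $\delta>d(t,s)$, and $d$ is continuous.

\begin{lem}\label{twopoint}
Let $\psi\in C^1$. Suppose that $d-\psi$ has a local maximum at a point $(t,s)$ with $t,s>0$, relative to $\{t'\le t,\ s'\le s\}$, and that $\delta:=d(t,s)\in(0,1]$. Then there is a unit vector $\nu$ such that
\[
D_1:=\Omega^1_t+\kappa\delta\nu\ \subset\ D_2:=e^\delta\Omega_s^2,
\]
and a point $x_0\in\partial D_1\cap\partial D_2$ at which $D_1$ has an exterior ball of radius $\kappa\delta$. Moreover, with $w_i=w_{D_i}$,
\[
\sigma_1=\liminf_{\ell\downarrow0}\frac{w_1(x_0-\ell\nu)}\ell\ \le\ \sigma_2=\limsup_{\ell\downarrow0}\frac{w_2(x_0-\ell\nu)}{\ell},
\]
and some $k\ge r/2$, we have
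\begin{equation}\label{two}
1+k\psi_t\le(\lambda_1(t)\sigma_1)^p,\qquad (e^{-\delta}\lambda_2(s)\sigma_2)^p\le1-ke^{-\delta}\psi_s .
\end{equation}
\end{lem}

\begin{proof}
By the minimality of $\delta$ there are $x\in\Gamma^1_t$ and $x_0=x+\kappa\delta\nu\in\partial D_2$. The ball $B_{\kappa\delta}(x)$ lies in $D_2$, so star-shapedness gives $x_0\cdot\nu\ge r$. Put $k=x_0\cdot\nu-\kappa$.

For $t'\le t$ let $\delta'=\delta+\psi(t',s)-\psi(t,s)\ge d(t',s)$. The ball $B_{\kappa\delta'}(e^{\delta'-\delta}x_0)$ does not meet $\Omega^1_{t'}$. At $(x,t)$ its boundary moves in the direction $\nu$ with velocity $k\psi_t$. Lemma \ref{slope}(b) gives the first inequality.

For $s'\le s$ let $\delta'=\delta+\psi(t,s')-\psi(t,s)$. The ball $e^{-\delta'}B_{\kappa\delta'}(x)$ lies in $\Omega^2_{s'}$. At $(e^{-\delta}x_0,s)$ its boundary moves with velocity $-ke^{-\delta}\psi_s$. Lemma \ref{slope}(a) gives the second inequality.
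\end{proof}

\subsection{The Velocity Bound}

\begin{prop}\label{velocity}
There is $M$ such that every star-shaped solution satisfies
\[
\Omega_t\subset(t/s)^M\Omega_s\qquad\text{for }0<s\le t\le\min\{T,1\}.
\]
Moreover $|Du|\le C(1+1/t)^{1/p}$. For each $\tau>0$, the function $u$ and the radial function of $\Gamma_t$ are Lipschitz in space and time on $\{t\ge\tau\}$, uniformly in $T$.
\end{prop}

\begin{proof}
1. Take $\Omega^1=\Omega^2=\Omega$ and $\psi=M\log(t/s)$. Since $u\le C$, Lemma \ref{balls}(b) gives $d(t,s)\le C(t-s)^{1/(1+p)}$ for $s\le t$. Suppose that $d-\psi$ is positive somewhere. Then its maximum is attained at a point with $0<s<t$. There $\delta=d(t,s)$ satisfies
\begin{equation}\label{short}
t-s\le\log(t/s)\le\delta/M,\qquad\text{and hence}\qquad\delta^p\le C/M .
\end{equation}
Apply Lemma \ref{twopoint}. We have $1-ke^{-\delta}\psi_s\le(t/s)(1+k\psi_t)$. So for large $M$, \eqref{two}, \eqref{mono} and \eqref{short} yield
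\begin{equation}\label{loss}
\sigma_1\ge cM^{1/p},\qquad \sigma_2\le(1+3\delta)\sigma_1 .
\end{equation}
We will contradict the second inequality. We fix a small $\rho_0$ first and then take $M$ large. The constants $c,C$ below are independent of both.

\medskip
2. \emph{Choice of a scale.} For $\xi\in\partial D_1$ let $m(\xi,\ell)=\sup_{B_\ell(\xi)}w_1$. Fix $A=C/\rho_0\ge1$ so that $m(x_0,\rho_0)\le A\rho_0$. The exterior ball at $x_0$ gives $\sigma_1\le C(m(x_0,\delta)/\delta+\delta)$. Thus $m(x_0,\delta)/\delta\ge cM^{1/p}>A$. Let $\rho\in(\delta,\rho_0]$ be the first radius after $\delta$ with $m(x_0,\rho)=A\rho$. Then
\begin{equation}\label{above}
m(x_0,\ell)\ge A\ell\quad\text{for }\delta\le\ell\le\rho,\qquad \rho/\delta\ge cM^{1/p}/A\gg1 .
\end{equation}
Let $P=P_\rho$ be the point of $D_1$ associated with $x_0$, so that $cA\rho\le w_1(P)\le A\rho$. Let $\omega$ and $G$ be the harmonic measure and the Green function of $D_1$ with pole $P$, and let $S=\partial D_1\cap B_\rho(x_0)$.

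\medskip
3. \emph{At scale $\delta$, the slope is comparable to $A$ on most of $S$.} Since $w_1$ is superharmonic, (E1), (E3) and the maximum principle give $G\le C\rho^{2-N}w_1/(A\rho)$ outside $B_{c\rho/2}(P)$. Hence
\[
\omega(B_{\delta/2}(\xi))\le C(\delta/\rho)^{N-1}\,\frac{m(\xi,\delta)}{A\delta}\qquad(\xi\in S).
\]
Any subset of $S$ is covered by $C(\rho/\delta)^{N-1}$ such balls centered in it. Therefore $\omega\{\xi\in S: m(\xi,\delta)\le\e A\delta\}\le C\e$.

Next, $Z(x)=e^{2\delta}w_1(e^{-\delta}x)-w_1(x)$ is harmonic in $D_1$. On $\partial D_1$ we have $Z(\xi)\ge c\,m(\xi,\delta)$, by \eqref{dil} and (E1). The interior gradient estimate gives $Z(P)\le CA\delta$. Therefore $\omega\{\xi: m(\xi,\delta)\ge A\delta/\e\}\le C\e$. Fixing $\e$ small, we find that
\[
S'=\{\xi\in S:\ \e A\delta\le m(\xi,\delta)\le A\delta/\e\}\qquad\text{has}\qquad\omega(S')\ge c .
\]

\medskip
4. \emph{The points of $S'$ lag behind.} Let $\xi\in S'$ and $\xi'=\xi-\kappa\delta\nu\in\Gamma_t$. By \eqref{mono} and \eqref{short}, $\Omega_{t'}\subset e^\delta\Omega_t$ for $s\le t'\le t$. So, by (E1),
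\[
u\le Cm(\xi,C\delta)\le CA\delta\qquad\text{in }B_{2\kappa\delta}(\xi')\times[s,t].
\]
For large $M$ we have $(t-s)F(CA)\le\delta F(CA)/M<\kappa\delta/2$. If $B_{\kappa\delta}(\xi')$ did not meet $\Omega_s$, Lemma \ref{balls}(b) would contradict $\xi'\in\Gamma_t$. Hence $\dist(\xi,\Omega_s)\le r\delta/2$, and $B_{r\delta/2}(\xi)\subset D_2$ by \eqref{dil}. Now (E1) in $D_2$ gives $w_2(\xi)\ge c\,m(\xi,\delta)\ge cA\delta$.

The function $z=w_2-w_1\ge0$ is harmonic in $D_1$ and equals $w_2$ on $\partial D_1$. We conclude that $z(P)\ge cA\delta$.

\medskip
5. \emph{The gain reaches $x_0$.} Let $\ell_j=\theta^j\rho$, and let $H_j$ be the harmonic replacement of $w_1$ in $D_1\cap B_{\ell_j}(x_0)$. Then $0\le w_1-H_j\le C\ell_j^2$. Since $H_0(P)\le A\rho$, (E2) gives $z\ge c(\delta/\rho)H_0$ near $x_0$.

If $\ell_j\ge\delta$ and $\rho_0$ is small, then \eqref{above} and (E1) give $H_j(P_{\ell_{j+1}})\ge c\ell_j$. Also $0\le H_{j+1}-H_j\le C\ell_j^2$ in $D_1\cap B_{\ell_{j+1}}(x_0)$. By (E2), $H_{j+1}\le(1+C\ell_j)H_j$ near $x_0$. So if $J$ is the first index with $\ell_J<\delta$, then $H_J\le2H_0$ near $x_0$. Finally $w_1-H_J\le C\delta|x-x_0|$, because of the exterior ball. Altogether
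\[
w_2\ge w_1+c\,\frac\delta\rho\,\big(w_1-C\delta|x-x_0|\big)\qquad\text{near }x_0 .
\]
Since $\sigma_1$ is large, $\sigma_2\ge(1+c\delta/\rho_0)\sigma_1$. This contradicts \eqref{loss} if $\rho_0$ is small. Thus $d\le\psi$, which proves the inclusion.

\medskip
6. After a translation in time, the inclusion and \eqref{mono} show that the radial function is Lipschitz in time, with constant $C(1+1/t)$. Let $y\in\Omega_t$ and $\ell=\dist(y,\Gamma_t)$. The balls $e^{-C(1+1/t)(t-t')}B_\ell(y)$ lie in $\Omega_{t'}$ for $t'\le t$ near $t$. Lemma \ref{slope}(a), the Hopf lemma and (E1) give $F(cu(y,t)/\ell)\le C(1+1/t)$. The bound on $Du$ follows from the interior gradient estimate. Comparison with dilations then shows that $\lambda$ and $u$ are Lipschitz in time.
\end{proof}

\subsection{Uniqueness}
The velocity bound degenerates at $t=0$, so the criterion of \cite{GlK} does not apply. We absorb the large velocities by a change of time instead.

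\begin{prop}\label{unique}
Two star-shaped solutions with the same initial set and volume coincide.
\end{prop}

\begin{proof}
It suffices to prove this on some interval $[0,T]$. Let $K=1+7/r$. Call $\e>0$ \emph{admissible} if
\[
\Omega^i_t\subset e^{K\e}\Omega^j_{t+\e}\qquad\text{for }t\in[0,T]\text{ and }\{i,j\}=\{1,2\}.
\]
By continuity, any small $\e$ is admissible once $T$ is small. We show that if $\e$ and $T$ are below a fixed threshold and $\e$ is admissible, then so is $\e/2$. Iterating this proves the proposition.

Admissibility and \eqref{mono} give $\Omega^1_t\supset e^{-K\e}\Omega^2_{(t-\e)_+}$. Hence $\lambda_1(t)\le e^{g(t)}\lambda_2(s)$ for $t\le s\le t+\e$, where
\[
g(t)=2(N+2)K\e+\log\lambda_2((t-\e)_+)-\log\lambda_2(t+\e)\ \ge0 .
\]
The function $g$ is uniformly small, and
\[
\int_0^Tg\le C\e T+2\e\osc_{[0,T+\e]}\log\lambda_2 .
\]
Therefore $\tau(t)=\e/8+4K\max\{p,1\}\int_0^t(g+\e)$ satisfies $\tau\le\e/4$.

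We claim that $d(t,t+\tau(t))\le K\tau(t)$ on $[0,T]$. At $t=0$ this holds strictly, by \eqref{dil} and \eqref{mono}. If the claim fails, choose $T'\le T$ such that the maximum of $d(t,t+\tau)-K\tau$ over $[0,T']$ lies in $(0,\e]$. Let
\[
\psi(t,s)=K\tau(t)+\frac{(s-t-\tau(t))^2}{2\beta}.
\]
For small $\beta$, the maximum of $d-\psi$ over $t\le T'$ is attained at a point with $t>0$, $t<s<t+\e$ and $0<\delta\le2K\e$. There $\psi_t=K\tau'-(1+\tau')\psi_s$. With $Y=(e^{-\delta}\lambda_2(s)\sigma_2)^p$, the inequalities \eqref{two} give
\[
kK\tau'+(1+\tau')e^\delta(Y-1)\le e^{p(g+\delta)}Y-1 .
\]
By the choice of $\tau$ we have $e^{p(g+\delta)}\le1+\tau'$ and $2\delta\le\tau'$. Hence $kK\tau'\le(1+\tau')e^\delta-1\le3\tau'$. This is false, since $kK>3$.

The claim and \eqref{mono} give $\Omega^1_t\subset e^{K\e/2}\Omega^2_{t+\e/2}$. The other inclusion follows by symmetry.
\end{proof}

\section{Flat Solutions}\label{sec:flat}

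Fix a compact interval $I\subset(0,\infty)$. In this section constants depend only on $N$, $F$ and $I$.

\begin{thm}\label{epsreg}
There are $\e_0,c,\alpha,C>0$ with the following property. Let $(\Omega,u)$ be a solution in $Q_1$ with $0\in\Gamma$. Let $\ell=a(x\cdot n+F(a)t)$ with $a\in I$ and $|n|=1$. Suppose that, for some $\e\le\e_0$,
\[
\lambda\le\e^2,\qquad \{\ell>\e\}\subset\Omega,\qquad |u-\ell|\le\e\ \text{ in }\ov\Omega .
\]
Then in $\ov\Omega\cap Q_c$ the gradient $Du$ is continuous and $\|Du(\cdot,t)-an\|_{C^\alpha}\le C\e$. In $Q_c$, the set $\Gamma$ is a $C^1$ graph in the direction $n$, on which $\V=F(|Du|)$. Its time slices are real analytic, with uniform bounds on the derivatives of each order.
\end{thm}

\subsection{The Linearized Inequalities}
We must let the slope depend on time. Let $a(t)$ be continuous, with values in a fixed compact neighborhood of $I$ in $(0,\infty)$, and let $b'=F(a)$. Rotate so that $n=e_N$, and put
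\[
y=x+b(t)e_N,\qquad U=\frac u{a(t)},\qquad v=\frac{U-y_N}{\e}\ \text{ on }\ov\Omega,\qquad \mu(t)=aF'(a)\in[\mu_-,\mu_+].
\]
We may assume $\mu_+\ge1$. Cylinders are now taken in the variables $(y,t)$. Our standing hypothesis is
\begin{equation}\label{stand}
\lambda\le\e^2,\qquad\{y_N>2\e\}\subset\Omega .
\end{equation}
We call the solution \emph{$\e$-flat with respect to $(a,n)$} if \eqref{stand} holds, $b(0)=0$, and $|v|\le1$ in $\ov\Omega\cap Q_1$. In that case $\Gamma\subset\{|y_N|\le\e\}$.

\begin{lem}\label{lin}
Let $\varphi,D\varphi,D^2\varphi,\varphi_t$ and $\gamma,D\gamma,D^2\gamma$ be continuous and bounded by $K$. Let $X=(y_0,t_0)\in\ov\Omega$ with $|v(X)|\le K$. Let $\rho>0$, and let $\e$ be small depending on $K$ and $\rho$.
\begin{enumerate}[(i)]
\item If $X\in\Omega$ and $v-\varphi-\gamma U$ has a local minimum in $y$ at $X$, then $\Delta(\varphi+\gamma y_N)\le C_K\e$ at $X$.
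\item If $X\in\Gamma$ minimizes $v-\varphi-\gamma U$ in $\ov\Omega\cap(B_\rho(y_0)\times(t_1,t_0])$ for some $t_1<t_0$, then $\varphi_t\ge\mu(\partial_N\varphi+\gamma)-C_K\e$ at $X$.
\end{enumerate}
The same holds for $-v$ in place of $v$.
\end{lem}

\begin{proof}
Add a constant to $\varphi$ so that the minimum is zero. Then
\[
U\ge\frac{y_N+\e\varphi}{1-\e\gamma}
\]
in $\ov\Omega$ near $X$, with equality at $X$. The Laplacian of the right side is $\e\Delta(\varphi+\gamma y_N)+O(\e^2)$, and $\Delta U=O(\e^2)$. This gives (i).

In (ii), the inequality also holds at points outside $\Omega$ near $X$. Indeed, by \eqref{stand} such a point lies below a point of $\Gamma$ in $B_\rho(y_0)$, and $y_N+\e\varphi$ increases with $y_N$. Thus Definition \ref{def:sol}(ii) applies to the test function $A(y_N+\e\varphi)$, for every positive constant $A$ smaller than the value of $a/(1-\e\gamma)$ at $X$. The zero set of this function moves with velocity $F(a)+\e\varphi_t+O(\e^2)$. Hence
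\[
F(a)+\e\varphi_t\ge F\big(a(1+\e\partial_N\varphi+\e\gamma)\big)-C_K\e^2 ,
\]
which gives (ii). For $-v$ the inequalities are reversed, and we use Definition \ref{def:sol}(i).
\end{proof}

\subsection{The Harnack Inequality}

\begin{lem}\label{growth}
There are $T,c,\e_1>0$ with the following property. Let $\e\le\e_1$, and assume \eqref{stand} in $Q_{3/4}$. Let $\bar v$ be either $v$ or $-v$, and let $z\in B_{1/8}(e_N/2)$. Suppose that $\bar v\ge0$ in $\ov\Omega\cap Q_{3/4}$, and that $\bar v(z,t)\ge1$ for at least half of the times $t\in[-T,-T/2]$. Then $\bar v\ge c$ in $\ov\Omega\cap Q_c$.
\end{lem}

\begin{proof}
Let $\eta=1/(4\sqrt N)$, $T=\eta/(12\mu_+)$ and $g(t)=\min\{\bar v(z,t),1\}$. By the interior Harnack inequality, $\bar v\ge c_1g-C\e$ on $\{|y'|\le1/2,\ y_N=\eta\}$.

Since $\int_{-T}^{-T/2}g\ge T/4$, there is a continuous $\chi$ supported in $[-T,-T/2]$ with $0\le\chi\le8g/T$ and $\int\chi=3/2$. Put
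\[
m(t)=-1+\int_{-T}^t\chi-\frac{3\mu_+}\eta(t+T).
\]
Then $m\le1/2$ on $[-T,0]$, and $m\ge1/4$ on $[-T/2,0]$. With $\theta=\mu_-c_1T/24$, define
\[
q=1-8|y'|^2+8Ny_N^2,\qquad\gamma=c_1g(t)q,\qquad\varphi=\theta\big(q-1+m(t)-2y_N/\eta\big).
\]
Suppose that $\bar v-\varphi-\gamma U$ has a negative minimum over $\ov\Omega\cap\{|y'|\le1/2,\ |y_N|\le\eta,\ -T\le t\le0\}$. At the minimum point $|v|\le C$, and so $y_N=U-\e v\ge-C\e$.

The point is not on $\{y_N=\eta\}$, where $\varphi\le-\theta$ and $\gamma U\le c_1g$. It is not on $\{|y'|=1/2\}$, where $q\le-1/2$ and $\varphi<0$. It is not in $\Omega$, by Lemma \ref{lin}(i), because $\Delta(\varphi+\gamma y_N)\ge16\theta-C\e$.

So it lies on $\Gamma$, where $U=0$ and $|y_N|\le C\e$, and therefore $\varphi>0$ there. This forces $t>-T$ and $q\ge1/3$. Lemma \ref{lin}(ii) gives
\[
\theta m'\ge\mu\big(c_1g/3-2\theta/\eta\big)-C\e .
\]
But $\theta m'\le\mu_-c_1g/3-3\theta\mu_+/\eta$, a contradiction for small $\e$. Hence $\bar v\ge\varphi+\gamma U\ge\theta/8$ near the origin.
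\end{proof}

Let the solution be $\e$-flat, and let $X\in\Gamma\cap Q_{3/4}$. Suppose that $v$ oscillates by at most $2\vartheta$ in $\ov\Omega\cap Q_\rho(X)$, where $C\e\le\rho\le\vartheta\le1$. Rescale this cylinder to unit size, and add a constant to $b$ so that either the upper or the lower bound for $v$ becomes zero. For one of the two choices, Lemma \ref{growth} applies with $\e\vartheta/\rho$ in place of $\e$. So the oscillation in $Q_{c\rho/2}(X)$ is at most $(2-c)\vartheta$. We iterate this, and recall that every vertical segment across $\{|y_N|\le\e\}$ meets $\Gamma$. We obtain $\beta\in(0,1)$ such that
\begin{equation}\label{holder}
|v(X')-v(X)|\le C(|X'-X|+\e)^\beta\qquad\text{for }X\in\Gamma\cap Q_{3/4},\ X'\in\ov\Omega\cap Q_{3/4}.
\end{equation}

\subsection{Improvement of Flatness}
Let $P_s$ be the Poisson kernel on $\R^{N-1}$, and let $\Lambda=(-\Delta_{y'})^{1/2}$. For constant $\mu>0$ and $\beta\in(0,1)$, the function
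\begin{equation}\label{duhamel}
Z(y,t)=\int_{-1}^t\big(P_{y_N+\mu(t-s)}*g(\cdot,s)\big)(y')\,ds
\end{equation}
is harmonic in $\R^N_+$ and satisfies $Z_t-\mu\partial_NZ=g$ on $\{y_N=0\}$. Moreover
\begin{equation}\label{maxreg}
\sup_{-1\le t\le0}\|Z(\cdot,t)\|_{C^{1,\beta}(\R^N_+)}\le C\sup_s\|g(\cdot,s)\|_{C^\beta}.
\end{equation}
Indeed $|D^j(P_{y_N}*g)|\le Cy_N^{\beta-j}\|g\|_{C^\beta}$ for $j=1,2$. So, up to the factor $\sup\|g\|_{C^\beta}$, we have $|DZ|\le C$ and $|D^2Z|\le Cy_N^{\beta-1}$.

\begin{lem}\label{improve}
There are $\rho\in(0,1/4)$ and $\e_2>0$ with the following property. Let the solution be $\e$-flat with respect to $(a,n)$, with $0\in\Gamma$, $\e\le\e_2$ and $\osc a\le\e_2$. Then there is $(\tilde a,\tilde n)$ with $|\tilde a-a|+|\tilde n-n|\le C\e$ such that $u_{0,\rho}$ is $\e/2$-flat with respect to $(\tilde a(\rho\,\cdot),\tilde n)$.
\end{lem}

\begin{proof}
It suffices to prove the conclusion along a subsequence of any sequence with $\e_k\to0$ and $\osc a_k\to0$, with $\rho$ and $C$ universal. We may assume that $\mu_k(t)$ converges uniformly to a constant $\mu$. Below, $o(1)$ refers to $k\to\infty$.

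\medskip
1. By \eqref{holder}, along a subsequence the values of $v_k$ on $\Gamma_k$ converge uniformly to a $C^\beta$ function of $(y',t)$ on $\{|y'|\le1/2,\ -1/2\le t\le0\}$, which vanishes at the origin. Multiply it by a smooth cutoff equal to one for $|y'|\le3/8$, and call the result $f$. Let $W(y,t)=P_{|y_N|}*f(\cdot,t)$. Then $|v_k-W|\le C|y_N|^\beta+o(1)$ in $\ov\Omega_k\cap\{|y|\le1/4\}$.

For each $t$, let $y_N\gamma_k(y,t)$ be the harmonic function in $B_{1/4}$, odd in $y_N$, whose values on the upper hemisphere are $v_k-W$, cut off continuously to zero for $y_N\le2\e_k$. The functions $\gamma_k$ are continuous in $t$, and all their $y$-derivatives are uniformly bounded in $B_{1/8}$. Since $\Delta v_k=O(\e_k)$ and $y_N^\beta$ is superharmonic, the maximum principle gives
\begin{equation}\label{decomp}
v_k=W+y_N\gamma_k+o(1)\qquad\text{uniformly in }\ov\Omega_k\cap(B_{1/8}\times[-1/2,0]).
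\end{equation}
We may assume that $\gamma_k(y',0,t)$ converges weakly-$*$ to a function $\gamma(y',t)$.

\medskip
2. We claim that, in the sense of distributions,
\begin{equation}\label{limit}
f_t+\mu\Lambda f=\mu\gamma\qquad\text{for }|y'|<1/16,\ -1/2<t<0 .
\end{equation}
Fix $|y_0'|<1/16$, a time $t_1$, and small $0<\eta\le\delta$. For $t_1\le t\le t_1+\delta$ put
\begin{align*}
\varphi_k&=W\big(y+(\eta+\mu(t-t_1))e_N,t_1\big)+\mu\int_{t_1}^t\gamma_k(y',0,s)\,ds,\\
\psi&=C_1\delta^\beta\big(|y'-y_0'|^2-Ny_N^2+Ny_N+2N\mu(t-t_1)\big)+C_1\eta^\beta .
\end{align*}
By \eqref{decomp}, the error $E_k=v_k-\varphi_k-\gamma_kU_k$ satisfies $|E_k|\le C\delta^\beta+o(1)$, and $|E_k|\le C\eta^\beta+o(1)$ at $t=t_1$. So for large $C_1$ and $k$ we have $|E_k|<\psi$ at $t=t_1$ and in a fixed neighborhood of $\partial B_{1/8}$. Also
\[
\Delta(\varphi_k+y_N\gamma_k)=O(\delta),\qquad\Delta\psi=-2C_1\delta^\beta ,
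\]
and on $\Gamma_k$
\[
\partial_t\varphi_k-\mu_k(\partial_N\varphi_k+\gamma_k)=o(1),\qquad\psi_t-\mu_k\partial_N\psi=C_1N\mu\delta^\beta+o(1).
\]
Lemma \ref{lin} therefore rules out a negative minimum of $\psi\pm E_k$. Evaluate on $\Gamma_k$ at $y'=y_0'$, and let $k\to\infty$ and then $\eta\to0$. We get
\[
\Big|f(y_0',t_1+\delta)-\big(P_{\mu\delta}*f(\cdot,t_1)\big)(y_0')-\mu\int_{t_1}^{t_1+\delta}\gamma(y_0',s)\,ds\Big|\le C\delta^{1+\beta}.
\]
Dividing by $\delta$, integrating against a test function and letting $\delta\to0$ proves \eqref{limit}.

\medskip
3. For a smooth cutoff $\zeta$ supported in $\{|y'|<1/16,\ t>-1/2\}$ we have
\[
(\partial_t+\mu\Lambda)(\zeta f)=\mu\zeta\gamma+\zeta_tf+\mu[\Lambda,\zeta]f .
\]
The commutator is a pseudodifferential operator of order zero. So \eqref{maxreg}, applied three times with nested cutoffs, shows that $f(\cdot,t)$ is bounded in $C^{3,\beta}$ near the origin. By \eqref{limit}, $\nabla f$ is Lipschitz in time there. The function
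\[
\alpha_k(t)=\partial_NW(0^+,t)+\gamma_k(0,t)
\]
is bounded and continuous, and $f(0,t)=\mu\int_0^t\alpha_k+o(1)$ by \eqref{limit}. With $\xi=\nabla f(0,0)$, \eqref{decomp} gives, for small $\rho$,
\[
\Big|v_k-\xi\cdot y'-\alpha_k(t)y_N-\mu\int_0^t\alpha_k\Big|\le C\rho^2+o(1)\qquad\text{in }\ov\Omega_k\cap Q_{2\rho}.
\]
Fix $\rho$ with $C\rho\le1/4$. Set $\tilde a=a_k(1+\e_k\alpha_k)$, let $\tilde n$ be the direction of $(\e_k\xi,1)$, and let $\tilde b=\int_0^tF(\tilde a)$. Then $\tilde b=b_k+\e_k\mu\int_0^t\alpha_k+o(\e_k)$. Hence, for large $k$,
\[
|u_k/\tilde a-x\cdot\tilde n-\tilde b|\le\e_k\rho/2\qquad\text{in }\ov\Omega_k\cap Q_{2\rho}.
\]
The inclusion in \eqref{stand} follows by connectedness, and $\rho\lambda_k\le(\e_k/2)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{epsreg}]
Let $X=(x_0,t_0)\in\Gamma$ be close to the origin. After a fixed rescaling about $X$, the solution is $C\e$-flat, and we iterate Lemma \ref{improve}. We obtain pairs $(a_j,n_j)$ for which it is $C\e2^{-j}$-flat at scale $\rho^j$. In the original time variable, $|a_j-a_i|+|n_j-n_i|\le C\e2^{-i}$ for $j\ge i$. In particular $\osc a_j\le C\e$, so the iteration never stops.

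Let $\rho^\alpha=1/2$. At time $t_0$, both $u$ and $\Gamma_{t_0}$ are approximated at $x_0$ by a linear function and its zero set, with error $C\e|x-x_0|^{1+\alpha}$. Together with interior estimates, this gives the $C^\alpha$ bound on $Du(\cdot,t)-an$. Since $u$ is continuous, $Du$ is continuous in $\ov\Omega$.

Each $a_i$ is continuous, so $a_j-|Du(X)|\to0$ uniformly on the $j$th time interval. Hence the graph $\Gamma$ has a left time derivative at $X$, given by $\V=F(|Du(X)|)$. This derivative is continuous in $X$, so $\Gamma$ is $C^1$. Analyticity is proved in Appendix \ref{app:an}.
\end{proof}

We call $X\in\Gamma$ \emph{regular} if a rescaling about $X$ satisfies the hypotheses of Theorem \ref{epsreg} for some $I$.

Near a regular point with $\partial_Nu>0$ we will use the hodograph transform of \cite{KN}; see also \cite[Appendix C]{FK}. For a constant $a>0$, define $Y(y,t)$ for $y_N\ge0$ by $u(y',Y,t)=ay_N$. Then
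\begin{equation}\label{hodo}
\dv\A(DY)=\lambda/a\quad\text{in }\{y_N>0\},\qquad Y_t=\mathcal G(DY)\quad\text{on }\{y_N=0\},
\end{equation}
where, for $P=(P',P_N)$ with $P_N>0$,
\[
\A(P)=\Big(\frac{P'}{P_N},-\frac{\jp{P'}^2}{2P_N^2}\Big),\qquad\mathcal G(P)=-\jp{P'}\,F\Big(\frac{a\jp{P'}}{P_N}\Big).
\]
The matrix $D\A$ is positive definite, and $\partial\mathcal G/\partial P_N>0$.

\section{Lipschitz Solutions}\label{sec:lip}

We call a solution \emph{$L$-Lipschitz} if $\Omega=\{x_N>h(x',t)\}$ and both $h$ and $u$ are $L$-Lipschitz in space and time.

\subsection{A Liouville Theorem}

\begin{thm}\label{liouville}
Let $(\Omega,u)$ be an $L$-Lipschitz solution in $\R^N\times(-\infty,0]$ with $\lambda=0$. Then either $u\equiv0$ or $u$ is planar.
\end{thm}

Define the convex function
\[
\Phi(\xi,q)=-q+c_*\jp\xi .
\]
A front with $(\nabla h,h_t)=(\xi,q)$ has normal velocity $\V=-q/\jp\xi$, so that $\Phi=\jp\xi(\V-F(0))$. We first prove a strong maximum principle for $\Phi$.

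\begin{lem}\label{rigid}
In the setting of Theorem \ref{liouville}, suppose that $\Phi(\nabla h,h_t)\le\Phi^*$ almost everywhere. Suppose also that the origin is a regular point at which $\Phi(\nabla h,h_t)=\Phi^*$. Then $u$ is planar.
\end{lem}

\begin{proof}
Let $(\xi_0,q_0)$ be the gradient of $h$ at the origin, and let $u^0$ be the planar solution tangent to $u$ there.

\medskip
1. \emph{A direction of monotonicity.} Define
\[
\Psi=\big(\Phi^*-\Phi(\nabla h,h_t)\big)+c_*\Big(\jp{\nabla h}-\frac{1+\xi_0\cdot\nabla h}{\jp{\xi_0}}\Big).
\]
Both terms are nonnegative, and $\Psi$ vanishes exactly when $(\nabla h,h_t)=(\xi_0,q_0)$. On the other hand, $\Psi$ is affine in the gradient:
\[
\Psi=h_t+\mathbf v'\cdot\nabla h-\mathbf v_N,\qquad \mathbf v=\Big(-\frac{c_*\xi_0}{\jp{\xi_0}},\ \frac{c_*}{\jp{\xi_0}}-\Phi^*\Big).
\]
So the sets $\tilde\Omega_t=\Omega_t-t\mathbf v$ decrease in time. Let $\tilde u(x,t)=u(x+t\mathbf v,t)$. For $s<t$, the difference $\tilde u(\cdot,t)-\tilde u(\cdot,s)$ is bounded and harmonic in $\tilde\Omega_t$, and nonpositive on its boundary. The complement of $\tilde\Omega_t$ contains a cone. By the Phragm\'en--Lindel\"of principle, $\tilde u$ is nonincreasing in $t$. In this moving frame $u^0$ is stationary.

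\medskip
2. \emph{The slice at time zero is planar.} Let $Y$ be the hodograph transform of $\tilde u$ near the origin. It is Lipschitz and nondecreasing in $t$. By Theorem \ref{epsreg} and Schauder estimates it is smooth in $y$, uniformly in $t$. On $\{y_N=0\}$,
\[
\tilde\Psi:=Y_t=\tilde{\mathcal G}(DY),\qquad \tilde{\mathcal G}(P)=\mathcal G(P)+\mathbf v'\cdot P'-\mathbf v_N .
\]
Here $\tilde\Psi\ge0$ is $\Psi$ in the moving frame, and $\tilde\Psi(0,0)=0$.

The quotients $Z_\tau=(Y(\cdot,0)-Y(\cdot,-\tau))/\tau$ are nonnegative and bounded. By \eqref{hodo} they solve uniformly elliptic linear equations with uniformly smooth coefficients. Their boundary values are time averages of $\tilde\Psi$, so they are bounded in $C^2$. Along a sequence $\tau\to0$ they therefore converge in $C^1$, up to the boundary, to a solution $Z\ge0$ of
\[
\dv\big(D\A(DY(\cdot,0))DZ\big)=0,\qquad Z=\tilde\Psi(\cdot,0)\ \text{ on }\{y_N=0\}.
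\]
In particular $Z(0)=0$, and the tangential gradient of $Z$ vanishes at $0$. Hence
\[
0\ge\frac{\tilde\Psi(0,0)-\tilde\Psi(0,-\tau)}\tau\ \longrightarrow\ \frac{\partial\mathcal G}{\partial P_N}(DY(0,0))\,\partial_NZ(0).
\]
Thus $\partial_NZ(0)\le0$, and the Hopf lemma gives $Z\equiv0$.

So $(\nabla h,h_t)=(\xi_0,q_0)$ near the origin at time zero. This piece of $\Gamma_0$ is flat, and by the velocity law $|Du|$ is constant on it. Then $u(\cdot,0)$ and $u^0(\cdot,0)$ have the same Cauchy data there. By unique continuation, $u(\cdot,0)$ is linear in the connected set $\Omega_0$. Hence $\Omega_0$ is a half-space and $u(\cdot,0)=u^0(\cdot,0)$.

\medskip
3. \emph{Earlier times.} By Step 1, $u\ge u^0$ for $t\le0$. Suppose that $u(\cdot,t_1)\not\equiv u^0(\cdot,t_1)$. By the strong maximum principle, unique continuation and Step 1, we have $u>u^0$ in $\{u^0>0\}$ for all $t\le t_1$. Rescale about the origin by a large factor, so that $t_1>-T/2$ with $T$ as in Lemma \ref{growth}. That lemma then applies to $\bar v=v$, with $u^0$ as the reference solution and $\e$ small enough. It gives $v(0,0)\ge c$, whereas $v(0,0)=0$.
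\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
1. Let $X$ be a point at which $h$ is differentiable, with inner normal $n$ and velocity $\V$. Any blow-up at $X$ is Lipschitz, and harmonic in the half-spaces $\{x\cdot n+\V t>0\}$. So it equals $a(t)(x\cdot n+\V t)_+$. The slope $a\ge0$ is constant, because the blow-up is Lipschitz in $t$ uniformly in $x$. Testing with linear functions gives $\V=F(a)$ if $a>0$, and $\V\le F(0)$ if $a=0$. Consequently:
\begin{itemize}
\item if $\Phi>0$ at $X$, then the rescalings converge to the planar solution with slope $F^{-1}(\V)$;
\item if $\Phi\le0$ at $X$, then the rescalings of $u$ converge to zero.
\end{itemize}

\medskip
2. Let $\Phi^*$ be the essential supremum of $\Phi(\nabla h,h_t)$, and suppose $\Phi^*\le0$. The nonnegative measure $\Delta u(\cdot,t)$ lives on $\Gamma_t$, and gives a ball $B_\rho(x)$ mass at most $C\rho^{N-2}\sup_{B_{2\rho}(x)}u$. So it is absolutely continuous with respect to surface measure. By Step 1, for almost every $t$ its density vanishes almost everywhere. Then $u(\cdot,t)$ is harmonic in $\R^N$ and vanishes on an open set. Hence $u\equiv0$.

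\medskip
3. Now let $\Phi^*>0$. Choose points of differentiability $X_j$ at which the gradients converge to some $(\xi_0,q_0)$ with $\Phi(\xi_0,q_0)=\Phi^*$. The slopes at $X_j$ converge to some $a_0>0$. Let $(h^0,u^0)$ be the corresponding planar solution through the origin, and put
\[
E_j(\rho)=\sup_{Q_1}\big(|h_{X_j,\rho}-h^0|+|u_{X_j,\rho}-u^0|\big).
\]
Fix $\e>0$ so small that Theorem \ref{epsreg} applies to any solution within $2\e$ of $(h^0,u^0)$ in this sense. The function $E_j$ is continuous, and $\lim_{j\to\infty}\lim_{\rho\to0}E_j(\rho)=0$ by Step 1.

Suppose that $E_j(\rho_j)=\e$ for infinitely many $j$ and some $\rho_j>0$. A subsequence of the rescalings at $(X_j,\rho_j)$ converges to an $L$-Lipschitz solution at distance exactly $\e$ from $(h^0,u^0)$. It satisfies $\Phi\le\Phi^*$, since $\Phi$ is convex. By Theorem \ref{epsreg} the origin is regular for it, and the values of $Du$ at the origin converge. So the limit is tangent to $u^0$ at the origin, where $\Phi=\Phi^*$. By Lemma \ref{rigid} it equals $u^0$. This is a contradiction.

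Hence, for some $j$, we have $E_j(\rho)<\e$ for all $\rho>0$. For large $\rho$, the rescalings about a fixed point of $\Gamma_0$ are then within $2\e$ of $(h^0,u^0)$. Theorem \ref{epsreg} gives $[Du(\cdot,t)]_{C^\alpha}\le C\rho^{-\alpha}$ in the cylinder of size $c\rho$. Letting $\rho\to\infty$, we see that $u(\cdot,t)$ is linear in $\Omega_t$, with nonzero gradient. This gradient does not depend on $t$, because $u$ is Lipschitz. So $u$ is planar.
\end{proof}

\subsection{Local Regularity}
For $X=(x,t)\in\Gamma$, let $m(X,\rho)=\rho^{-1}\sup_{B_\rho(x)}u(\cdot,t)$. This is a continuous function of $(X,\rho)$.

\begin{prop}\label{dich}
Let $(\Omega,u)$ be an $L$-Lipschitz solution in $Q_1$ with $\lambda\le L$. For each $\eta>0$ there is $\rho_\eta>0$, depending only on $\eta,N,F,L$, such that the following holds for $X\in\Gamma\cap Q_{1/2}$ and $\rho\le\rho_\eta$.
\begin{enumerate}[(i)]
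\item If $m(X,\rho)\ge\eta$, then $u_{X,\rho}$ satisfies the hypotheses of Theorem \ref{epsreg} with $I=[\eta/2,2L]$.
\item If $m(X,\rho)<\eta$, then $m(X,\rho')<2\eta$ for all $\rho'\le\rho$.
\end{enumerate}
\end{prop}

\begin{proof}
Take any sequence of such solutions and points, with $\rho_k\to0$ and $m(X_k,\rho_k)\ge\eta$. A subsequence of the rescalings converges to a nonzero solution as in Theorem \ref{liouville}, which is therefore planar. So, given $\e\le\e_0$, the hypotheses of Theorem \ref{epsreg} hold with this $\e$ once $\rho_\eta$ is small. This proves (i).

If $\e$ is small, we also get $|m(X,\rho')-m(X,\rho)|<\eta$ for all $\rho'\le\rho$ in case (i). For $\rho'\ge c\rho$ this follows from flatness, and for $\rho'\le c\rho$ from the gradient estimate. If (ii) failed, we would contradict this at an intermediate scale where $m=\eta$.
\end{proof}

\begin{thm}\label{local}
Let $(\Omega,u)$ be an $L$-Lipschitz solution in $Q_1$, with $\lambda$ bounded and $u>0$ in $\Omega$. Then $Du$ extends continuously to $\ov\Omega\cap Q_1$. Let $\Sigma=\Gamma\cap\{Du=0\}$.
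\begin{enumerate}[(a)]
\item Every point of $\Gamma\setminus\Sigma$ is regular.
\item $\mathcal H^{N-1}(\Sigma_t)=0$ for every $t$.
\item Let $\Omega^\infty$ be a blow-up of $\Omega$ at a point of $\Sigma$, and let $K_t=\R^N\setminus\Omega^\infty_t$. Then $K_t=K_s+\ov B_{c_*(t-s)}$ for $s<t$, and each $\Omega^\infty_t$ is convex.
\end{enumerate}
\end{thm}

\begin{proof}
After rescaling we may work near a point $X\in\Gamma\cap Q_{1/4}$.

Suppose first that $\limsup_{\rho\to0}m(X,\rho)>0$. Then $m(X,\rho)>\eta$ for some $\eta>0$ and some $\rho\le\rho_\eta$. The same holds at all nearby $X'\in\Gamma$, including those at later times. By Proposition \ref{dich}(i), the conclusions of Theorem \ref{epsreg} hold in a full neighborhood of $X$, and $Du(X)\ne0$.

Suppose instead that $m(X,\rho)\to0$. Given $\eta$, choose $\rho\le\rho_\eta$ with $m(X,\rho)<\eta$. The same holds at nearby $X'\in\Gamma$. By Proposition \ref{dich}(ii), $u\le2\eta\dist(x,\Gamma_t)$ near $X$. The interior gradient estimate gives $|Du|\le C\eta$ near $X$. So $Du\to0$ at $X$. This proves the continuity of $Du$, and (a).

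For (b), cut a bounded Lipschitz domain out of $\Omega_t$ near a given boundary point. Let $G$ and $\omega$ be its Green function and harmonic measure. Since $u$ is positive and superharmonic, $G\le Cu$ away from the pole. By (E3), $\omega(B_\rho(x))=o(\rho^{N-1})$ at each point $x\in\Sigma_t$ near the given one. So this part of $\Sigma_t$ has zero harmonic measure. By Dahlberg's theorem \cite{Da}, harmonic measure and surface measure on a Lipschitz domain have the same null sets.

In (c), the blow-up of $u$ is zero. Lemma \ref{balls}(b), applied to the limit with $A=\lambda=0$, shows that balls in $K_s$ expand with speed $c_*$. Since $K_s$ is the closure of its interior, $K_t\supset K_s+\ov B_{c_*(t-s)}$. The opposite inclusion is the limit of Lemma \ref{balls}(a).

Now let $x\in\partial\Omega_t^\infty$. For each $s<t$ there is $y_s\in K_s$ with $|x-y_s|=c_*(t-s)$, and $B_{c_*(t'-s)}(y_s)\subset K_{t'}$ for $t'>s$. Letting $s\to-\infty$ along a sequence, we find a unit vector $\nu$ with
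\begin{equation}\label{support}
\{z:(z-x)\cdot\nu>c_*(t-t')\}\subset K_{t'}\qquad\text{for all }t'\text{ for which }K_{t'}\text{ is defined}.
\end{equation}
In particular $\Omega^\infty_t$ has a supporting half-space at each boundary point, so it is convex.
\end{proof}

\section{Regularity, Wedges and Long Time Behavior}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{velocity} gives the bounds in (a). It also shows that, near each point of $\Gamma$ with $t>0$, a rotation and a rescaling turn $u$ into a Lipschitz solution. Theorems \ref{local} and \ref{epsreg} then give the continuity of $Du$ and parts (b)--(d). The last assertion in (b) is the Hopf lemma. Part (e) is Proposition \ref{unique}.
\end{proof}

From now on $p=2$. Following \cite{FK}, a bounded open set $D\supset B_\rho$ has \emph{$\rho$-reflection} if, for all $|\nu|=1$ and $s>\rho$, the reflection of $D\cap\{x\cdot\nu>s\}$ across $\{x\cdot\nu=s\}$ lies in $D$. We use the following result.

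\begin{thm}[{\cite[Theorem 5.1]{FK}}]\label{FKthm}
There is $C_N>0$ such that, if $\Omega_0\supset\ov B_\rho$ has $\rho$-reflection and $\rho<C_NV^{1/(N+1)}$, then \eqref{PV} has a viscosity solution on $[0,\infty)$ which stays in a fixed class $\S_{r,R}$ and is continuous in the Hausdorff distance. As $t\to\infty$, modulo translations, $\Omega_t$ converges in the Hausdorff distance to the equilibrium ball of volume $V$, and $u$ converges uniformly to the equilibrium profile.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main2}(a)]
By Proposition \ref{velocity}, Proposition \ref{dich} applies uniformly at all points of $\Gamma$ with $t\ge1$. The equilibrium profile has slope one on its boundary. Fix a small scale $\ell$ at which Proposition \ref{dich} applies with $\eta=1/2$. By uniform convergence, $m(X,\ell)\ge1/2$ for all $X\in\Gamma$ once $t$ is large. So all these points are regular, with uniform bounds on the derivatives of each order. Interpolation turns Hausdorff convergence into convergence in $C^k$. Convergence in $C^2$ gives uniform convexity.
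\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(b)]
1. \emph{The initial set.} Fix $V$ and $\rho$ as in Theorem \ref{FKthm}. For large $R$ let
\[
\Omega_0=\{|x|^2-\rho^2\cos(x_1/\rho)<R^2\}.
\]
This set is uniformly convex, with analytic boundary. If $y$ is the reflection of a point $x$ with $x\cdot\nu>s>\rho$, then $|y|^2=|x|^2-2s|x-y|$. Since $\rho^2\cos(x_1/\rho)$ is $\rho$-Lipschitz, $\Omega_0$ has $\rho$-reflection.

By uniqueness, $\Omega_t$ is invariant under $x_1\mapsto-x_1$ and under orthogonal maps of $(x_2,\dots,x_N)$. Let $e(t)$ be the radius of the equator $\Gamma_t\cap\{x_1=0\}$. Then $e(0)=(R^2+\rho^2)^{1/2}$.

\medskip
2. \emph{The equator recedes too fast.} Let $T_1=7R/8$. For $t\le T_1$, Lemma \ref{balls}(a) gives $B_{R/10}\subset\Omega_t$, so $\lambda\le CR^{-N-2}$. Here $C$ is independent of $R$. Let $H(\nu,t)$ be the support function of $\Omega_t$, and put $\eta=C'R^{-2N-2}$. We claim that, for large $C'$,
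\begin{equation}\label{supp}
H(\nu,t)\le H(\nu,0)-(1-\eta)t\qquad\text{for }|\nu|=1,\ t\le T_1 .
\end{equation}
Otherwise there is a first time at which the left side exceeds the right side by some small $\beta>0$, for some $\nu$. At this time $\Omega_t\subset B_{2R}$. Comparison with the torsion function of a slab bounds the slope at the touching point by $2R\lambda$. Lemma \ref{slope}(b) gives $\eta\le(2R\lambda)^2$, a contradiction.

Consider the point of $\Gamma_0$ in the $(x_1,x_2)$-plane with $x_1=\pi\rho$ and $x_2>0$. It lies at distance $R_1=(R^2-\rho^2)^{1/2}$ from the origin, and its normal $\nu$ is radial. So $H(\nu,0)=R_1$ and $\nu_2=(1-\pi^2\rho^2/R_1^2)^{1/2}$. By \eqref{supp},
\[
e(T_1)\le\frac{R_1-(1-\eta)T_1}{\nu_2}=\frac R8+\Big(\frac{\pi^2}{16}-\frac12\Big)\frac{\rho^2}R+O(R^{-3}).
\]
On the other hand,
\[
e(0)-T_1=\frac R8+\frac{\rho^2}{2R}+O(R^{-3}).
\]
Since $\pi^2<16$, we have $e(T_1)<e(0)-T_1$ for large $R$. The function $e$ is continuous, and locally Lipschitz for $t>0$. Hence, for $t_0$ in a set of positive measure, $e'(t_0)=-c$ with $c=c(t_0)>1$.

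\medskip
3. \emph{The singularity is a wedge.} Let $X=(e(t_0)e_2,t_0)$. If $X$ were regular, its normal would be $e_2$ by symmetry, and its velocity would exceed $-1$. So $X\in\Sigma$.

Let $\Omega^\infty$ be a blow-up at $X$. It is defined for all $t\in\R$. It is even in $x_1$ and invariant under translations in $x_3,\dots,x_N$, and $-ct\,e_2\in\partial\Omega_t^\infty$. At each boundary point $x$ of $\Omega_0^\infty$ there is a normal $\nu$ as in \eqref{support}. Therefore
\[
-ct\nu_2-x\cdot\nu\le-t\qquad\text{for all }t\in\R,
\]
which forces $\nu_2=1/c$. Translation invariance gives $\nu_j=0$ for $j\ge3$. So only two normals are possible, and by symmetry both occur. Thus $\Omega_0^\infty$ is the wedge about $-e_2$ of half-angle $\theta$, where $\sin\theta=1/c$. The limit does not depend on the sequence, so it is the tangent cone. By symmetry the same holds along the whole equator.
\end{proof}

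\appendix

\section{Testing with Balls}\label{app:slope}

\begin{proof}[Proof of Lemma \ref{slope}]
Take $x_0=0$ and $n=e_N$, and write $u(x)=u(x,t_0)$.

\medskip
(a) Let $q_\rho=x_N-|x|^2/2\rho$, which is positive exactly in $B_\rho(\rho e_N)$. Let $\sigma$ be the supremum of those $s$ for which $u\ge sq_\rho$ near $0$ for some $\rho$. By the Hopf lemma, $\sigma>0$.

We first show that $\V\ge F(\sigma)$. Let $0<s<s'<\sigma$, and choose $\rho$ so small that $u\ge s'q_\rho$ in $B_\rho(\rho e_N)\subset B(t_0)$. Let $q(\cdot,t)$ be the translate of $q_\rho$ whose positivity ball is internally tangent to $B(t)$ at the point with inner normal $e_N$. Then $q_t=\V$ and $|Dq|=1$ at $(0,t_0)$. For $K$ large and then $\eta$ small, $s(q+Kq^2)$ is subharmonic in the annulus $\{0<q<\eta\}$. It is strictly less than $u$ on $\{q=\eta\}$ at time $t_0$, and hence at nearby times. By the maximum principle, $u\ge sq$ in a backward neighborhood of $(0,t_0)$. Definition \ref{def:sol} gives $\V\ge F(s)$.

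It remains to show that $\limsup u(\ell e_N)/\ell\le\sigma$ when $\sigma<\infty$. Suppose that $u(\ell e_N)\ge(\sigma+\beta)\ell$ along a sequence $\ell\to0$, with $\beta>0$. Take $s<\sigma$ and $\rho$ with $u\ge sq_\rho$ near $0$. In $B_\ell(\ell e_N)$ the function $u-sq_\rho$ is nonnegative and has bounded Laplacian. At the center it is at least $\beta\ell$. By the Poisson formula it is at least $(c\beta-C_{s,\rho}\ell)q_\ell$, with $c=c(N)$. So $u\ge(s+c\beta/2)q_\ell$ near $0$ for small $\ell$. This is impossible if $s$ is close to $\sigma$.

\medskip
(b) Now let $q_\rho=x_N+|x|^2/2\rho$. Let $\sigma$ be the infimum of those $s>0$ for which $u\le sq_\rho$ in $\ov\Omega_{t_0}$ near $0$ for some $\rho$. It is finite, by the exterior ball. The argument above, with the supersolution $s(q-Kq^2)$ for $s>\sigma$, gives $\V\le F(\sigma)$.

Suppose that $u(\ell e_N)\le(\sigma-\beta)\ell$ along a sequence $\ell\to0$. We have $u\le C\ell$ in $B_{4\ell}$, and $\Omega_{t_0}$ is Lipschitz. So the functions $u(\ell\,\cdot)/\ell$ are uniformly H\"older continuous in $B_2$. Hence $u\le(\sigma-\beta/2)x_N$ in $B_{c\ell}(\ell e_N)$, with $c$ independent of $\ell$.

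Take $s>\sigma$ and $\rho$ with $u\le sq_\rho$ in $\ov\Omega_{t_0}$ near $0$. In $\{q_\rho>0\}\cap B_{2\ell}$ the function $sq_\rho-u$ is nonnegative. Its Laplacian is bounded above there, because $\Delta u\ge-\lambda$ in the sense of distributions. It is at least $\beta\ell/4$ in $B_{c\ell}(\ell e_N)$. For $\ell\ll\rho$ this domain is smoothly close to a half-ball, and the Hopf lemma gives
\[
sq_\rho-u\ge(c'-C_{s,\rho}\ell)q_\rho\qquad\text{in }\{q_\rho>0\}\text{ near }0,
\]
with $c'>0$ independent of $s$, $\rho$ and $\ell$. This is impossible if $s$ is close to $\sigma$. So $\liminf u(\ell e_N)/\ell\ge\sigma$.
\end{proof}

\section{Higher Regularity}\label{app:an}

We complete the proof of Theorem \ref{epsreg} with the parameter method of Angenent \cite{An}, in the local form used in \cite{KPS}.

Rotate so that $n=e_N$, and rescale about a point of $\Gamma$ by a fixed factor. The hodograph transform $Y$ then solves \eqref{hodo} in $\ov{B_1^+}\times[-1,0]$, with
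\[
\sup_t\|DY(\cdot,t)-e_N\|_{C^\alpha}\le C\e .
\]
Note that $D\A(e_N)$ is the identity and that $D\mathcal G(e_N)=\mu e_N$, where $\mu=aF'(a)$. Let $\mathcal X$ be the Banach space of functions $Z$ on $\ov{B_1^+}\times[-1,0]$ with $Z$ and $DZ$ continuous and $\sup_t\|Z(\cdot,t)\|_{C^{1,\alpha}}<\infty$.

Let $\zeta(y,t)$ be a smooth cutoff supported in $Q_{1/2}$ and equal to one near $(0,0)$. For small $\sigma\in\R^{N-1}\times\{0\}$ put
\[
Y^\sigma(y,t)=Y(y+\sigma\zeta(y,t),t),\qquad M=\mathrm{Id}+\sigma\otimes D\zeta .
\]
Since $\det M=1+\dv(\sigma\zeta)$, a change of variables gives
\[
\dv\big(\A^\sigma(DY^\sigma)-(\lambda/a)\sigma\zeta\big)=\lambda/a,\qquad Y_t^\sigma=\mathcal G^\sigma(DY^\sigma)\ \text{ on }\{y_N=0\},
\]
where
\[
\A^\sigma(P)=(\det M)M^{-1}\A(M^{-T}P),\qquad\mathcal G^\sigma(P)=\mathcal G(M^{-T}P)+\zeta_t\,\sigma\cdot M^{-T}P .
\]
The difference $Z=Y^\sigma-Y$ is supported in the support of $\zeta$, and $\|Z\|_{\mathcal X}\le C(\e+|\sigma|)$. Extended by zero, it solves
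\begin{equation}\label{linsys}
\Delta Z=\dv\mathbf f\ \text{ in }\R^N_+,\qquad Z_t-\mu\partial_NZ=g\ \text{ on }\{y_N=0\},\qquad Z(\cdot,-1)=0,
\end{equation}
with
\begin{align*}
\mathbf f(\sigma,Z)&=\chi\big(DZ-\A^\sigma(DY+DZ)+\A(DY)+(\lambda/a)\sigma\zeta\big),\\
g(\sigma,Z)&=\chi\big(\mathcal G^\sigma(DY+DZ)-\mathcal G(DY)-\mu\partial_NZ\big).
\end{align*}
Here $\chi$ is a cutoff supported in $Q_{3/4}$ and equal to one on $Q_{1/2}$.

For given data $(\mathbf f,g)$, let $Z_1(\cdot,t)$ be the decaying solution of $\Delta Z_1=\dv\mathbf f$ with zero boundary values. Let $Z_2$ be given by \eqref{duhamel}, with $g+\mu\partial_NZ_1$ in place of $g$. Put $\mathcal T(\mathbf f,g)=Z_1+Z_2$. By Schauder estimates and \eqref{maxreg}, $\mathcal T$ maps continuous data which are uniformly $C^\alpha$ in $y$ boundedly into $\mathcal X$. Taking the Fourier transform in $y'$ shows that a compactly supported solution of \eqref{linsys} equals $\mathcal T(\mathbf f,g)$. Thus $Y^\sigma-Y$ is a fixed point of
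\[
Z\longmapsto\mathcal T\big(\mathbf f(\sigma,Z),g(\sigma,Z)\big).
\]

Since $F$ is analytic, this map is holomorphic in $(\sigma,Z)$ near the origin of $\mathbb C^{N-1}\times\mathcal X_{\mathbb C}$. Its value at $Z=0$ has norm at most $C|\sigma|$. Its derivative in $Z$ has norm at most $C(\e+|\sigma|+\|Z\|)$. For small $\e$ it is therefore a contraction of a fixed small ball, for all complex $\sigma$ in a fixed neighborhood of zero. The fixed point is a bounded holomorphic function of $\sigma$, and for real $\sigma$ it equals $Y^\sigma-Y$.

Evaluating at $(y,t)=(0,0)$, we see that $\sigma\mapsto Y(\sigma,0)-Y(0,0)$ has a bounded holomorphic extension to a fixed neighborhood of zero. This function parametrizes the contact line near the chosen point. Hence the contact line is real analytic, with uniform bounds. \qed

\end{document}
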